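\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[left=2.65cm,right=2.65cm,top=2.7cm,bottom=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Divergent normal forms of polynomial Hamiltonians]{Divergent Birkhoff normal forms of polynomial Hamiltonians:\\ Cubic potentials and the H\'enon--Heiles family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in any number $n\geq2$ of degrees of freedom and for every nonresonant frequency vector, the Birkhoff normal form of a typical polynomial Hamiltonian of any given degree $d\geq3$ diverges. This already happens for cubic potentials, and for all but countably many ratios of the coupling constants of the nonresonant H\'enon--Heiles system. We also give an explicit quartic example with two degrees of freedom.
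\end{abstract}

\maketitle

\section{Introduction}

The convergence of the series of perturbation theory has been a basic question of Hamiltonian mechanics since the work of Poincar\'e~\cite{Po} and Birkhoff~\cite{Bi}. Its simplest instance concerns a real-analytic Hamiltonian near an elliptic equilibrium,
\begin{equation}\label{E.H}
H(q,p)=\omega\cdot I+O_3(q,p)\,,\qquad I_j:=\tfrac12(q_j^2+p_j^2)\,,\qquad (q,p)\in\RR^{2n}\,,
\end{equation}
where $O_k$ denotes terms of order at least~$k$. We always assume that $\omega\in\RR^n$ is \textsl{nonresonant}, that is, $k\cdot\omega\neq0$ for all $k\in\ZZ^n\setminus\{0\}$. A formal canonical transformation tangent to the identity then turns $H$ into a uniquely determined power series $B_H(I)$, the \textsl{Birkhoff normal form}. We say that $B_H$ diverges if it converges on no neighborhood of $I=0$.

Siegel~\cite{Si} showed that the normalizing transformation is generically divergent. Whether the invariant series $B_H$ itself can diverge, a question raised by Eliasson, was understood much later. P\'erez-Marco~\cite{PM} proved a dichotomy: in a finite-dimensional affine space of Hamiltonians with fixed~$\omega$, either all the normal forms converge, or they diverge outside a pluripolar set. Gong~\cite{Go} constructed divergent normal forms for some Liouville frequencies, Krikorian~\cite{Kr} proved generic divergence for analytic symplectic maps, and Fayad~\cite{Fa} gave entire Hamiltonians with divergent normal form for every nonresonant $\omega$ and every $n\geq2$.

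These divergence results use infinitely many Taylor coefficients, which are adjusted to an infinite sequence of resonances. Hence they do not decide which alternative of the dichotomy holds for polynomials of a given degree. As far as we know, no polynomial Hamiltonian~\eqref{E.H} had been shown to have a divergent normal form. Yet polynomials are the systems for which these series are usually computed. The standard example is the H\'enon--Heiles family~\cite{Co,HH}
\begin{equation}\label{E.HH}
H=\tfrac12|p|^2+\tfrac12(\omega_1^2q_1^2+\omega_2^2q_2^2)+a\,q_1^3+b\,q_1q_2^2\,;
\end{equation}
see~\cite{CEG} for a numerical study of formal integrals in such models. Note that a natural Hamiltonian $\frac12|p|^2+V(q)$ takes the form~\eqref{E.H} at a nondegenerate minimum of $V$ after a linear change of $q$ and the dual change of~$p$.

Our main result settles the dichotomy for polynomials in all degrees, in all dimensions and for all frequencies. We call a subset of $\CC^N$ or $\RR^N$ \textsl{thin} if it is covered by the zero sets of countably many holomorphic functions, each defined and not identically zero on a connected open subset of~$\CC^N$. A thin subset of $\RR^N$ is meager and has measure zero, and it is countable if $N=1$.

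\begin{The}\label{T.main}
Let $n\geq2$ and let $\omega\in\RR^n$ be nonresonant. For all but countably many $b\in\RR$, the cubic form $W:=q_1^3+q_2^3+b\,q_1q_2^2$ has the following properties:
\begin{itemize}
\item[i)] The Birkhoff normal form of $\omega\cdot I+W$ diverges.
\item[ii)] Let $H$ be any analytic Hamiltonian~\eqref{E.H}, and let $\cP$ be a finite-dimensional vector space of analytic functions of order $O_3$ that contains a function of the form $W+O_4$. Then the Birkhoff normal form of $H+P$ diverges for all $P\in\cP$ outside a thin set.
\end{itemize}
In particular, for each $d\geq3$, the normal form diverges for all polynomial Hamiltonians~\eqref{E.H} of degree at most $d$ outside a thin set, and likewise among those of the form $\omega\cdot I+P(q)$.
\end{The}

The H\'enon--Heiles family does not contain these forms~$W$, and it requires a separate computation.

\begin{The}\label{T.HH}
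Let $\omega_1,\omega_2>0$ have irrational ratio. Then the Birkhoff normal form of~\eqref{E.HH} diverges for all but countably many values of $b/a$.
\end{The}

Some exceptions are necessary, since the cases $b/a\in\{0,\frac12\}$ are integrable. We do not identify the exceptional sets in these two theorems. However, one can write down concrete examples of degree four.

\begin{The}\label{T.explicit}
Let $(\omega_1,\omega_2)$ be nonresonant with $|\omega_2|<|\omega_1|$, and let $\lambda$ be transcendental over $\QQ(\omega_1,\omega_2)$. Then the Birkhoff normal form of
\begin{equation}\label{E.explicit}
H=\omega_1I_1+\big(\omega_2+I_1+q_2+q_1q_2\big)I_2+\lambda\, q_2^3
\end{equation}
diverges. For instance, one can take $\omega=(\sqrt2,1)$ and $\lambda=\pi$.
\end{The}

The bounds $n\geq2$ and $d\geq3$ in Theorem~\ref{T.main} are optimal. Taking $\cP=\RR W$, we see that one cubic form makes the normal form of every analytic Hamiltonian with frequency~$\omega$ diverge, and the exceptional set on the line $H+tW$ is countable rather than just polar. For a potential on a torus, the trigonometric polynomial $W(\sin q_1,\sin q_2)$ does the same. There is also a consequence for integrability. By Ito's theorem~\cite{It}, if~\eqref{E.H} has $n$ functionally independent commuting analytic first integrals near the origin, then it has a convergent normalization. Hence none of the above systems with divergent normal form is analytically integrable on any neighborhood of the equilibrium, however small.

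The idea of the proof comes from the work of Enciso, Garz\'on and Peralta-Salas~\cite{EGP} on low-energy dynamics. They show that, when the frequency ratio is rational, the lowest resonant coefficient is a nontrivial function of the potential that governs a subharmonic Melnikov function, and they obtain hyperbolic periodic orbits from it. We use the same coefficient, with two changes. First, we keep $\omega$ fixed and reach the rational ratios by moving along the complexified Lyapunov family of periodic orbits. A nonzero resonant coefficient then produces a pole in one coefficient of $B_H$, and poles that accumulate at the origin force divergence. Second, in~\cite{EGP} the coefficient is made nonzero by varying a derivative of the potential whose order is that of the resonance. Polynomials do not have this freedom, so we differentiate with respect to a single coupling constant and let the unperturbed nonlinear motion supply the high harmonics. This last device goes back to Poincar\'e's nonintegrability theorem~\cite{Po}. Terms given by two resonant coefficients over a small divisor also underlie~\cite{Go,Fa}, the use of a small action to tune a resonance appears in~\cite{Fa}, and normal forms with poles along resonances are studied in~\cite{GS}.

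In Section~\ref{S.BNF} we expand the normal form along the Lyapunov family and derive a criterion for divergence. Section~\ref{S.Mel} reduces this criterion to a Melnikov computation. Theorems~\ref{T.main}--\ref{T.explicit} are proved in Sections~\ref{S.main}--\ref{S.explicit}. Two technical proofs are postponed to Sections~\ref{S.Floquet} and~\ref{S.saddle}, and Appendix~\ref{A.cubic} records the solutions of the cubic oscillator.

\section{Computation of the normal form along the Lyapunov family}\label{S.BNF}

We use the variables $x_j:=(q_j+ip_j)/\sqrt2$, $y_j:=(q_j-ip_j)/\sqrt2$ and the complex time $\tau:=-it$. Denoting by a prime the derivative in~$\tau$, we have $I_j=x_jy_j$ and
\[
(x,y)'=X_H(x,y):=(\partial_yH,-\partial_xH)\,,\qquad \{F,G\}:=\partial_xF\cdot\partial_yG-\partial_yF\cdot\partial_xG\,.
\]
Hamiltonians may now have complex coefficients, which does not affect the existence and uniqueness of~$B_H$. A \textsl{family} $H_\lambda$, $\lambda\in\CC^N$, is a function that is holomorphic near $\{0\}\times\CC^N\subset\CC^{2n}\times\CC^N$ and has the form~\eqref{E.H}, with $\omega$ independent of~$\lambda$. We fix a bounded open set $\Lambda\subset\CC^N$ and write
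\[
s:=x_1y_1\,,\qquad w:=(x_2,y_2,\dots,x_n,y_n)\,.
\]
The following statement combines Lyapunov's center theorem with Floquet theory. Its proof is given in Section~\ref{S.Floquet}.

\begin{Pro}\label{P.Floquet}
On a small polydisk there is a holomorphic canonical transformation, tangent to the identity and holomorphic in $\lambda\in\Lambda$, after which
\begin{equation}\label{E.Floquet}
H_\lambda=h(s,\lambda)+\sum_{j\geq2}\Omega_j(s,\lambda)\,I_j+O(|w|^3)\,.
\end{equation}
\end{Pro}

The surface $\{w=0\}$ is filled by the Lyapunov orbits $\Gamma_s:=\{x_1y_1=s,\ w=0\}$. We set
\[
\Omega_1:=\partial_sh\,,\qquad \varrho:=\Omega_2/\Omega_1\,,\qquad d_k:=k\cdot\Omega\quad\text{for }k\in\ZZ^n\setminus\{0\}\,.
\]
Observe that $d_k(0,\lambda)=k\cdot\omega\neq0$. Choose $r>0$ so small that $\Omega$ is bounded and $|\Omega_1|\geq|\omega_1|/2$ for $|s|<r^2$ and $\lambda\in\Lambda$. Let $\cM$ be the ring of quotients of a holomorphic function on $\{|x_1|,|y_1|<r\}\times\Lambda$ by a finite product of divisors~$d_k$. The \textsl{weight} of a monomial $x^\alpha y^\beta$ is $\alpha-\beta$. We denote by $F_k$ the part of weight~$k$ of a series $F$, and by $\langle F\rangle$ its part of weight zero. In this section, \textsl{degree} means degree in~$w$.

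\begin{Pro}\label{P.mero}
There are functions $b_\alpha(s,\lambda)\in\cM$ such that, after Taylor expansion at $s=0$,
\[
B_{H_\lambda}(s,I_2,\dots,I_n)=\sum_{\alpha}b_\alpha(s,\lambda)\,I_2^{\alpha_2}\cdots I_n^{\alpha_n}\,.
\]
\end{Pro}

\begin{proof}
We work with formal series in $w$ with coefficients in~$\cM$. The bracket of terms of degrees $i$ and $j$ has a part of degree $i+j-2$, coming from the variables~$w$, and a part of degree $i+j$. Thus, if $\chi$ is homogeneous of degree $j\geq3$, its time-one map changes the Hamiltonian by $-\sum_kd_k\chi_k$ plus terms of higher degree.

Let $R$ be the part of degree $j$ of the Hamiltonian. Its weights satisfy $|k_2|+\dots+|k_n|\leq j$, so all but finitely many of the corresponding divisors satisfy $|d_k|\geq1$ everywhere. Hence $\chi:=\sum_{k\neq0}R_k/d_k$ has coefficients in~$\cM$, and its time-one map replaces $R$ by $\langle R\rangle$. Doing this for $j=3,4,\dots$ we obtain a series of weight zero with coefficients in~$\cM$. No divisor vanishes at $s=0$, so Taylor expansion turns this procedure into a formal normalization at the origin. The result is $B_{H_\lambda}$ by uniqueness.
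\end{proof}

From now on $l/m$ denotes a fraction in lowest terms with $m\geq3$, and $k_*:=(-l,m,0,\dots,0)$. For a fixed~$\lambda$, a root $s_*$ of $\varrho=l/m$ is a \textsl{simple resonance} if
\[
\partial_s\varrho(s_*)\neq0\qquad\text{and}\qquad d_k(s_*)\neq0\quad\text{for all }k\notin\ZZ k_*\,.
\]
After the steps of degree less than $m$, the Hamiltonian reads
\begin{equation}\label{E.partial}
H_\lambda\circ\Phi_\lambda=\cN(I,\lambda)+R\,,\qquad R=O(|w|^m)\,,
\end{equation}
where $\Phi_\lambda$ includes the transformation of Proposition~\ref{P.Floquet}. Only divisors with $k\notin\ZZ k_*$ have been used, so $\Phi_\lambda$, $\cN$ and $R$ are holomorphic near $\Gamma_{s_*}$ at a simple resonance. The terms of $R$ of degree $m$ and weight $\pm k_*$ can be written, for $s\neq0$, as
\[
R^+=\gamma^+(s,\lambda)\,x_1^{-l}x_2^m\,,\qquad R^-=\gamma^-(s,\lambda)\,x_1^{l}\,y_2^m\,.
\]
We call $\gamma^\pm$ the \textsl{resonant coefficients}. Their product $C:=\gamma^+\gamma^-$ belongs to~$\cM$, and its denominator involves only divisors with $k\notin\ZZ k_*$.

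\begin{Pro}\label{P.pole}
Near a simple resonance, the function $b_{(m-1,0,\dots,0)}+m^2C/d_{k_*}$ is holomorphic.
\end{Pro}

\begin{proof}
By uniqueness, we may finish the normalization of~\eqref{E.partial} in any way. Solving degree by degree as above, we find $\chi=O(|w|^m)$ with coefficients in~$\cM$ such that $\{\chi,\cN\}=R-\langle R\rangle$ and $\langle\chi\rangle=0$. Its time-one map transforms~\eqref{E.partial} into
\[
\cN+\langle R\rangle+\tfrac12\{R+\langle R\rangle,\chi\}+O(|w|^{3m-4})\,.
\]
Here $3m-4>2m-2$, and all terms of nonzero weight have degree at least $2m-2$. Therefore, up to degree $2m-2$, the normal form is $\cN+\langle R\rangle+\frac12\langle\{R,\chi\}\rangle$. The first two summands are regular at~$s_*$. In degree $2m-2$, the third involves only the parts of degree $m$ of $R$ and~$\chi$, and only the bracket in~$w$. The part of degree $m$ of $\chi$ is regular at $s_*$ except for the term $(R^+-R^-)/d_{k_*}$. This term contributes
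\[
-\frac{\partial_{x_2}R^+\,\partial_{y_2}R^-}{d_{k_*}}=-\frac{m^2C}{d_{k_*}}\,I_2^{m-1}\,.\qedhere
\]
\end{proof}

We say that a Hamiltonian is \textsl{obstructed} if its \textsl{twist} $\partial_s\varrho(0)$ is nonzero and there is a sequence of simple resonances $s_j\to0$ at which the corresponding functions $C$ do not vanish.

\begin{Cor}\label{C.div}
The Birkhoff normal form of an obstructed Hamiltonian diverges.
\end{Cor}

\begin{proof}
If $B_H$ converges on a polydisk of radius $\delta<r^2$, then the Taylor series of every $b_\alpha$ converges for $|s|<\delta$, so no $b_\alpha$ has a pole there. But by Proposition~\ref{P.pole}, each $s_j$ is a pole of some~$b_\alpha$.
\end{proof}

\begin{Rem}\label{R.inv}
The functions $\Omega$ and $b_\alpha$ are determined by $B_H$. By Proposition~\ref{P.pole}, being obstructed is thus a property of $B_H$ alone. It is preserved when $H$ is replaced by $\varepsilon^{-2}H(\varepsilon\,\cdot)$ with $\varepsilon\neq0$, since this replaces $B_H(I)$ by $\varepsilon^{-2}B_H(\varepsilon^2I)$.
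\end{Rem}

\section{Computation of the resonant coefficients}\label{S.Mel}

We first show that it suffices to find one obstructed member of a family.

\begin{Pro}\label{P.spread}
If $H_{\lambda_0}$ is obstructed for some $\lambda_0$, then $H_\lambda$ is obstructed for all $\lambda\in\CC^N$ outside a thin set.
\end{Pro}

\begin{proof}
The twist is an entire function of $\lambda$ that does not vanish at~$\lambda_0$. The complement of its zero set is connected, so it is a countable union of connected, relatively compact open subsets $\Lambda\ni\lambda_0$. Fix one of them. For $l/m$ close to $\omega_2/\omega_1$, the equation $\varrho(s,\lambda)=l/m$ has a unique root $s_{l/m}(\lambda)$ in a small fixed disk, on which $\partial_s\varrho\neq0$. This root is holomorphic on $\Lambda$ and tends to $0$ as $l/m\to\omega_2/\omega_1$.

Consider the fractions associated with the resonances $s_j$ of $H_{\lambda_0}$, for large~$j$. Evaluated at $(s_{l/m}(\lambda),\lambda)$, the numerator of $C$ and the divisors $d_k$ with $k\notin\ZZ k_*$ are holomorphic functions on $\Lambda$ that do not vanish at~$\lambda_0$. Outside their zero sets, $H_\lambda$ is obstructed.
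\end{proof}

In the rest of this section $H_\lambda=H_0+\lambda F$, $\lambda\in\CC$, is a \textsl{reversible} family. By this we mean that it is invariant under $p\mapsto-p$, that is, under $\sigma(x,y):=(y,x)$. Let $s_*$ be a small simple resonance of~$H_0$. It continues to a holomorphic curve $s(\lambda)$ of simple resonances with the same fraction~$l/m$.

Let $f(u,\xi)$ be holomorphic for $u$ in an annulus centered at the origin and for small~$\xi$. We put
\[
\cD:=u\partial_u+\frac lm\,\xi\partial_\xi\,,\qquad [f]:=\text{the coefficient of }u^{-l}\xi^m\text{ in }f\,,
\]
so that $[\cD f]=0$. A \textsl{resonant sheet} at $s_*$ is a holomorphic map $Z(u,\xi)\in\CC^{2n}$ such that
\[
\Omega_1\cD Z=X_{H_0}(Z)\,,\qquad H_0\circ Z\text{ is constant}\,,\qquad Z(u,0)\in\Gamma_{s_*}\,,\qquad \partial_\xi Z(\cdot,0)\not\equiv0\,.
\]
It is a family of complex subharmonic solutions, and $[F\circ Z]$ is the first nontrivial Taylor coefficient of their Melnikov potential. The flow extends $Z$ along $\Gamma_{s_*}$, so the choice of annulus is immaterial.

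\begin{Pro}\label{P.Mel}
If there is a resonant sheet with $[F\circ Z]\neq0$, then $C(s(\lambda),\lambda)\not\equiv0$.
\end{Pro}

\begin{proof}
For a map $Y=(x,y)$ of the variables $(u,\xi)$, consider the action
\[
\cA_\lambda(Y):=\big[H_\lambda(Y)-\Omega_1\,y\cdot\cD x\big]\,,\qquad\text{with }\Omega_1=\Omega_1(s(\lambda),\lambda)\,.
\]
Its first variation is
\begin{equation}\label{E.var}
\big[(\partial_xH_\lambda+\Omega_1\cD y)\cdot\delta x+(\partial_yH_\lambda-\Omega_1\cD x)\cdot\delta y\big]\,.
\end{equation}
The action can be computed in any canonical coordinates. Indeed, a canonical transformation changes the pullback of $y\cdot dx$ by a closed form $df+c\,du/u$, and $[\cD f+c]=0$.

Let $Y_\lambda(u,\xi)$ be the image under $\Phi_\lambda$ of the point with $x_1=u$, $y_1=s(\lambda)/u$, $x_2=\xi$ and all other coordinates zero. By~\eqref{E.partial},
\begin{equation}\label{E.approx}
\Omega_1\cD Y_\lambda=X_{H_\lambda}(Y_\lambda)+O(\xi^{m-1})\,,\qquad \cA_\lambda(Y_\lambda)=\gamma^+(s(\lambda),\lambda)\,.
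\end{equation}

We claim that $Z-Y_0=O(\xi^{m-1})$ after multiplying the arguments of $Z$ by suitable nonzero constants, which does not affect the hypothesis. A rescaling of $u$ gives $Z=Y_0$ at $\xi=0$. Suppose that the lowest term of $Z-Y_0$ has order $j$ in~$\xi$, with $1\leq j\leq m-2$. Then it defines a Floquet solution of the variational equation along $\Gamma_{s_*}$ with multiplier $e^{2\pi ijl/m}$. The multipliers of $\Gamma_{s_*}$ are $1$ and $e^{\pm2\pi i\Omega_k/\Omega_1}$, $k\geq2$. As the resonance is simple, this forces $j=1$, and the solution is a multiple of the one given by $\partial_\xi Y_0(\cdot,0)$. A rescaling of $\xi$ removes this term, and the claim follows.

Put $Z_\lambda:=Y_\lambda+Z-Y_0$. By~\eqref{E.var}, \eqref{E.approx} and the claim, $\cA_\lambda(Z_\lambda)-\cA_\lambda(Y_\lambda)=[O(\xi^{2m-2})]=0$. The map $Z_0=Z$ is a critical point of~$\cA_0$, so
\[
\frac{d}{d\lambda}\Big|_{\lambda=0}\gamma^+(s(\lambda),\lambda)=[F\circ Z]-\frac{d\Omega_1}{d\lambda}\,[y\cdot\cD x]\,,
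\]
with $(x,y)=Z$. The variation of $\cA_0$ at $Z$ in the direction $\xi\partial_\xi Z$ equals $m\cA_0(Z)$, so $\cA_0(Z)=0$. Since $[H_0\circ Z]=0$, we get $[y\cdot\cD x]=0$. Hence the above derivative is nonzero.

By reversibility, $\sigma\Phi_\lambda\sigma$ also brings $H_\lambda$ to the form~\eqref{E.partial}, with $s^l\gamma^-$ in place of~$\gamma^+$. The same argument then gives $\gamma^-(s(\lambda),\lambda)\not\equiv0$.
\end{proof}

\begin{Cor}\label{C.Mel}
Assume that $\varrho(\cdot,0)$ is not constant and that the twist of $H_\lambda$ is not identically zero. Assume also that there are $\delta>0$ and a sequence of fractions $l/m\to\omega_2/\omega_1$ such that every root of $\varrho(s,0)=l/m$ with $|s|<\delta$ is a simple resonance and has a resonant sheet with $[F\circ Z]\neq0$. Then $H_\lambda$ is obstructed for all but countably many~$\lambda$.
\end{Cor}

\begin{proof}
Shrink $\delta$ so that $\varrho(s,0)\neq\omega_2/\omega_1$ on $|s|=\delta$. For some $\eta>0$ and all but finitely many of our fractions, $\varrho(s,\lambda)\neq l/m$ whenever $|s|=\delta$ and $|\lambda|<\eta$. The curve $\{\varrho=l/m\}$ in the bidisk $\{|s|<\delta,\ |\lambda|<\eta\}$ is then a finite branched cover of the $\lambda$-disk, so each of its irreducible components meets $\{\lambda=0\}$. By the hypothesis and Proposition~\ref{P.Mel}, none of the functions $\partial_s\varrho$, $C$ and $d_k$ with $k\notin\ZZ k_*$ vanishes identically on a component.

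Thus, for all but countably many $\lambda$ in the disk, the twist is nonzero and all the roots in $|s|<\delta$ associated with these fractions are simple resonances with $C\neq0$. Since the twist is nonzero, some of these roots tend to~$0$, so $H_\lambda$ is obstructed. We conclude by Proposition~\ref{P.spread}.
\end{proof}

\section{Proof of Theorem~\ref{T.main}: cubic potentials}\label{S.main}

We apply Corollary~\ref{C.Mel} with
\[
H_0:=\omega\cdot I+q_1^3+q_2^3\,,\qquad F:=q_1q_2^2\,.
\]
The system $H_0$ is separable. For $j=1,2$, the function $X=q_j/(2\omega_j)$ satisfies $X''=\omega_j^2(X+6X^2)$. With the notation of Appendix~\ref{A.cubic}, the Lyapunov orbits are $q_1=2\omega_1X(u,\nu/u)$, and
\[
\Omega=(\kappa(\nu)\,\omega_1,\omega_2,\dots,\omega_n)\,,\qquad \kappa(\nu)=1-60\nu+O(\nu^2)\,,
\]
where $s\mapsto\nu$ is a local biholomorphism fixing~$0$. In particular, the twist is nonzero.

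At a small root of $\varrho=l/m$ we have $l\neq0$, $\nu\neq0$ and $\Omega=(\frac ml\omega_2,\omega_2,\dots,\omega_n)$. This resonance is simple because $\omega$ is nonresonant. The formulas
\[
q_1=2\omega_1X(u,\nu/u)\,,\qquad q_2=\frac{2\omega_2\,\xi}{(1-\xi)^2}\,,\qquad q_3=\dots=q_n=0\,,
\]
together with the corresponding momenta, define a resonant sheet, on which the second oscillator has zero energy. By~\eqref{E.X},
\[
[F\circ Z]=8\,\omega_1\omega_2^2\,\kappa^2\;\frac{|l|\,\nu^{\max\{l,0\}}}{1-\nu^{|l|}}\binom{m+1}{3}\neq0\,.
\]
Therefore $\omega\cdot I+W$ is obstructed for all but countably many~$b$, and Corollary~\ref{C.div} gives~i).

Fix such a value of $b$, and let $P_0=W+O_4$ belong to~$\cP$. The Hamiltonians
\[
\varepsilon^{-2}H(\varepsilon\,\cdot)+\varepsilon^{-3}P_0(\varepsilon\,\cdot)\,,\qquad\varepsilon\in\CC\,,
\]
form a family whose member at $\varepsilon=0$ is $\omega\cdot I+W$. By Proposition~\ref{P.spread}, some member with $\varepsilon\neq0$ is obstructed. So is $H+\varepsilon^{-1}P_0$, by Remark~\ref{R.inv}. Applying Proposition~\ref{P.spread} to the family $H+P$, with $P$ in the complexification of~$\cP$, we obtain~ii). The last assertion of the theorem is the case where $H=\omega\cdot I$ and $\cP$ is spanned by the monomials in $(q,p)$, or in~$q$, of degrees between $3$ and~$d$. \qed

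\section{Proof of Theorem~\ref{T.HH}: the H\'enon--Heiles family}\label{S.HH}

By scaling we may take $a=1$. At $b=0$ the twist is nonzero, as in Section~\ref{S.main}, but the second oscillator is linear and has no high harmonics. We therefore apply Corollary~\ref{C.Mel} with $F:=q_1q_2^2$ and with $H_0$ the system with $b=\frac12$, which is the integrable case related to the Korteweg--de Vries hierarchy~\cite{Fo}. Its equations are
\begin{equation}\label{E.KdV}
q_1''=\omega_1^2q_1+3q_1^2+\tfrac12q_2^2\,,\qquad q_2''=(\omega_2^2+q_1)\,q_2\,.
\end{equation}
The Lyapunov orbits are $q_2=0$ and $q_1=U:=2\omega_1^2X(u,v)$, where $v=e^{-\Omega_1\tau}$ and $u=\nu/v$. By Proposition~\ref{P.Floquet}, the normal variational equation
\begin{equation}\label{E.Lame}
\psi''=(\omega_2^2+U)\,\psi
\end{equation}
has a solution $\psi=v^{-\varrho}\psi_0(u,v)$, with $\psi_0$ holomorphic near the origin and $\psi_0(0,0)=1$. We take $s$ so small that $2\varrho\notin\ZZ$. Then $\phi:=\psi^2$ has a unique primitive $g$ in~$\tau$ such that $v^{2\varrho}g$ is single valued on the orbit.

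\begin{Lem}\label{L.rho}
The function $\varrho(s)$ of $H_0$ is not constant.
\end{Lem}

\begin{proof}
The Lyapunov orbits are cycles on the curves $(U')^2=2U^3+\omega_1^2U^2+c$, which are smooth except for two values of~$c$. Continue the cycle along a path $c\to\infty$ that avoids these values. If $\varrho$ were constant, $e^{2\pi i\omega_2/\omega_1}$ would remain a multiplier of~\eqref{E.Lame} along the path. After rescaling $U$ by $c^{1/3}$ and $\tau$ by $c^{-1/6}$, the problem converges to $(U')^2=2U^3+1$, $\psi''=U\psi$. This equation has the independent solutions $(U'\pm1)^{1/3}$, so its multipliers are cube roots of unity. This contradicts the irrationality of $\omega_2/\omega_1$.
\end{proof}

The next formulas come from the double commutation method for Schr\"odinger operators~\cite{GT}. We verify them directly.

\begin{Lem}\label{L.sheet}
There is $\beta=\beta(s)\neq0$ such that, for every small $\eta$, the functions
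\[
q_1=U-2(\log\Theta)''\,,\qquad q_2=\frac{\eta\,\psi}{\Theta}\,,\qquad\text{with }\ \Theta:=1+\frac{\eta^2}{4\beta}\,g\,,
\]
solve~\eqref{E.KdV}.
\end{Lem}

\begin{proof}
The products of solutions of~\eqref{E.Lame} span the solutions of $\phi'''=4(\omega_2^2+U)\phi'+2U'\phi$. The function $G:=2U+\omega_1^2-4\omega_2^2$ is a nonzero periodic solution of this equation. It is therefore a multiple of the product of the two Floquet solutions of~\eqref{E.Lame}. With $f:=\phi'/\phi$, it follows that $\beta:=Gf-G'$ is a nonzero constant, proportional to their Wronskian.

Let $Q:=2U+8\omega_2^2-\omega_1^2-f^2$. Since $f'=2(\omega_2^2+U)-\frac12f^2$, we have $(Q\phi)'=-\beta\phi$, and hence $Q\phi=-\beta g$. The function $P:=\Theta'/\Theta$ satisfies $P'=fP-P^2$, which gives
\[
P'''+6(P')^2=\frac{\phi'''}{\phi}\,P-(4f'+f^2)P^2\,.
\]
Therefore
\begin{align*}
q_1''-\omega_1^2q_1-3q_1^2&=-2\big(P'''+6(P')^2-(\omega_1^2+6U)P'\big)\\
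&=2\beta P+2QP^2=2\beta\,\frac{\Theta'}{\Theta^2}=\tfrac12q_2^2\,.
\end{align*}
Finally, $q_2'/q_2=\frac12f-P$ yields $q_2''/q_2=\omega_2^2+U-2P'=\omega_2^2+q_1$.
\end{proof}

These solutions are holomorphic functions $Z(u,\xi)$ of $u$ and $\xi:=\eta v^{-\varrho}$. The energy $H_0\circ Z$ is annihilated by $u\partial_u+\varrho\,\xi\partial_\xi$. So it is constant when $\varrho(s)\notin\QQ$, and then for all small $s\neq0$ by Lemma~\ref{L.rho} and continuity. Since $n=2$ and $\partial_s\varrho\neq0$ for small $s\neq0$, every small resonance is simple, and $Z$ is a resonant sheet there.

Let us compute $[F\circ Z]$. We have $q_2^2=4\beta\,\Theta'/\Theta^2$. Since $[\,\cdot\,]$ vanishes on derivatives, integration by parts gives
\[
2\Big[\frac{P'\Theta'}{\Theta^2}\Big]=\Big[\frac{(\Theta')^3}{\Theta^4}\Big]=\frac23\Big[\frac{\Theta'\Theta''}{\Theta^3}\Big]=\frac13\Big[\frac{\Theta'''}{\Theta^2}\Big]\,,
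\qquad\text{so}\qquad
[q_1q_2^2]=-\frac{4\beta}3\Big[\frac{\Theta'''-3U\Theta'}{\Theta^2}\Big]\,.
\]
Suppose that $m=2M$ is even. Expanding $\Theta^{-2}$ in powers of~$\eta$, we see that $[F\circ Z]$ is a nonzero multiple of
\begin{equation}\label{E.J}
J:=\oint g^{M-1}\,(\phi''-3U\phi)\,\frac{dv}{v}\,.
\end{equation}
The integral is over a circle centered at the origin, and the integrand is single valued because $2M\varrho=l$. The following result is proved in Section~\ref{S.saddle}.

\begin{Pro}\label{P.saddle}
There are $\delta>0$ and $M_0$ such that $J\neq0$ whenever $|s|<\delta$, $\varrho(s)=l/(2M)$ and $M\geq M_0$.
\end{Pro}

Reduced fractions with even denominator are dense in~$\RR$, so Corollary~\ref{C.Mel} applies. The theorem follows from Corollary~\ref{C.div}. \qed

\section{Proof of Theorem~\ref{T.explicit}: an explicit example}\label{S.explicit}

Regard~\eqref{E.explicit} as a reversible family with $F:=q_2^3$. It already has the form~\eqref{E.Floquet}, with $\Omega=(\omega_1,\omega_2+s)$. The twist is nonzero, and the resonances $s=\omega_1l/m-\omega_2$ are simple and independent of~$\lambda$. We choose fractions $l/m\to\omega_2/\omega_1$ for which $s<0$. Discarding finitely many, we have $0<|l|\leq m-3$.

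For $\lambda=0$ the hyperplane $\{y_2=0\}$ is invariant. On it, $H_0=\omega_1s$, the first oscillator is harmonic, and $x_2$ solves the Riccati equation $x_2'=\Omega_2x_2+(1+q_1)x_2^2/\sqrt2$. Solving it, we obtain the resonant sheet
\[
x_1=u\,,\qquad y_1=\frac su\,,\qquad x_2=\frac{\xi}{1-\xi\,(g_0+g_+u+g_-u^{-1})}\,,\qquad y_2=0\,,
\]
where
\[
g_0:=\frac1{\sqrt2\,\Omega_2}\,,\qquad g_+:=\frac1{2(\Omega_2+\omega_1)}\,,\qquad g_-:=\frac{s}{2(\Omega_2-\omega_1)}\,.
\]
Thus $[F\circ Z]$ is $2^{-3/2}\binom{m-1}2$ times the coefficient of $u^{-l}$ in $(g_0+g_+u+g_-u^{-1})^{m-3}$. This coefficient is a nonempty sum of nonzero real terms, and the ratio of any two of them is a positive multiple of a power of $g_+g_-/g_0^2$. Since $s<0$ and $|\Omega_2|<|\omega_1|$, we have $g_+g_->0$. Hence $[F\circ Z]\neq0$, and $C(s,\cdot)\not\equiv0$ by Proposition~\ref{P.Mel}.

Starting from the polynomial~\eqref{E.explicit}, the function $C$ is computed by finitely many brackets and divisions by the $d_k$, which do not depend on~$\lambda$. At each resonance, $C(s,\cdot)$ is therefore a nonzero polynomial with coefficients in $\QQ(\omega_1,\omega_2,\sqrt2)$. It cannot vanish at a number that is transcendental over $\QQ(\omega_1,\omega_2)$. So~\eqref{E.explicit} is obstructed, and Corollary~\ref{C.div} applies. \qed

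\section{Proof of Proposition~\ref{P.Floquet}}\label{S.Floquet}

We use the holomorphic form of Lyapunov's center theorem~\cite[Chapter~II]{SM}. Since $\omega_j/\omega_1\notin\ZZ$ for $j\geq2$, there is a unique holomorphic invariant surface tangent to the $(x_1,y_1)$-plane. It has coordinates $(u,v)=(x_1,y_1)+O_2$ in which $u'=\Omega_1u$ and $v'=-\Omega_1v$, with $\Omega_1$ a function of~$uv$. The majorants in that theorem are uniform for $\lambda\in\Lambda$, so these objects are holomorphic in~$\lambda$.

On this surface, the Hamiltonian and the density of the symplectic form are first integrals, and hence functions of~$uv$. Multiplying $u$ and $v$ by a function of $uv$, we make them canonical. The Darboux theorem for a symplectic submanifold, with holomorphic parameters, extends them to canonical coordinates $(x_1,y_1,w)$, tangent to the original ones, in which the surface is $\{w=0\}$. By invariance, $H_\lambda=h(s,\lambda)+O(|w|^2)$.

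It remains to diagonalize the normal variational equation. We write it as $w'=\Omega_1\,(L_0+L_1(x_1,y_1))\,w$, where $L_0=\operatorname{diag}(\pm\omega_j/\omega_1)$ and $L_1(0)=0$. Let $D:=x_1\partial_{x_1}-y_1\partial_{y_1}$, and let $e$ be a coordinate vector with $L_0e=\mu e$. We seek a Floquet vector $E_\mu=e+f(x_1,y_1)$ with exponent $\Omega_1\,(\mu+\theta_\mu(s))$, where $f$ and $\theta_\mu$ vanish at the origin and $f$ contains no terms $s^je$. The equation to be solved is
\[
(D+\mu-L_0)f+\theta_\mu e=L_1(e+f)-\theta_\mu f\,.
\]
We use the norm $\|\sum c_{ij}x_1^iy_1^j\|:=\sum|c_{ij}|r^{i+j}$. The operator $D+\mu-L_0$ is diagonal on monomials. By nonresonance, its eigenvalues are bounded away from zero except on the terms $s^je$. So the left-hand side, as a linear map of $(f,\theta_\mu)$, has an inverse bounded independently of~$r$. Since $\|L_1\|=O(r)$, the contraction principle gives a solution for small~$r$, holomorphic in~$\lambda$.

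The symplectic product $c$ of $E_\mu$ and $E_{\tilde\mu}$ satisfies $Dc+(\mu+\tilde\mu+\theta_\mu+\theta_{\tilde\mu})c=0$. Separating weights, we find that $c=0$ unless $\tilde\mu=-\mu$. In that case $c(0)\neq0$, so $\theta_{-\mu}=-\theta_\mu$ and $c$ is a function of~$s$. After rescaling one vector of each pair by a function of~$s$, the $E_\mu$ form a symplectic matrix $E(x_1,y_1)$ with $E(0)=\mathrm{Id}$.

The matrix $\log E$ is Hamiltonian, so it is generated by a function quadratic in~$w$. The time-one map of this function fixes $\{w=0\}$ pointwise and has derivative $\mathrm{Id}\oplus E$ there. In the resulting coordinates the normal variational equation is diagonal, with entries $\pm\Omega_j(s,\lambda)$. This is~\eqref{E.Floquet}. \qed

\section{Proof of Proposition~\ref{P.saddle}}\label{S.saddle}

The function $U$ is holomorphic for $|\nu|<|v|<1$. Since~\eqref{E.Lame} is linear, $\psi$ and $g$ continue to the universal cover of this annulus. On compact sets they depend holomorphically on $\nu$ near $\nu=0$. At $\nu=0$ we have $U=2\omega_1^2v/(1-v)^2$, and substitution shows that
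\[
\psi=v^{-\varrho}\,\frac{1-Kv}{1-v}\,,\qquad g=\frac{v^{-2\varrho}}{2\omega_2}\,\frac{1-K^2v}{1-v}\,,\qquad K:=\frac{2\omega_2+\omega_1}{2\omega_2-\omega_1}\,.
\]Note that $|K|>1$. On the circle $|v|=1/|K|$ we have $|1-K^2v|=|K|\,|1-v|$, so $|g|$ is a nonzero constant there. The only critical point of $g$ is $v_*:=1/K$, which is a double zero of $g'=\psi^2$.

Write $v=v_*e^{i\theta}$ and $g=g(v_*)e^{iS(\theta)}$. The phase $S$ is real for real~$\theta$, and $dS/d\theta$ is periodic and vanishes only on $2\pi\ZZ$. Suppose that $dS/d\theta\geq0$; the other case is symmetric. Then $S=c\theta^3+O(\theta^4)$ with $c>0$. Hence $\operatorname{Im}S>0$ just above the nonzero points of $[-\pi,\pi]$, and near the origin in two sectors bisected by the rays $\arg\theta=\pi/6$ and $\arg\theta=5\pi/6$. We can therefore deform the circle into a contour through $v_*$ with two properties. Near $v_*$ it follows two of the three rays $\{z^3>0\}$, where $z$ is a local coordinate in which $g=g(v_*)e^{-z^3}$. On the rest of the contour, $|g|\leq(1-\epsilon)|g(v_*)|$ for some $\epsilon>0$.

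For small $\nu$, the simple zero of $\psi$ persists at a point $v_*(\nu)$. It is still a double zero of $g'=\psi^2$, so the coordinate $z$ persists too. A small deformation of the contour then has the same two properties, uniformly in~$\nu$. At $v_*(\nu)$ the amplitude in~\eqref{E.J} is
\[
\phi''-3U\phi=2(\psi')^2\,,
\]
which is bounded away from zero. The integral of $e^{-z^3}$ inwards along one of the rays and outwards along another is $\Gamma(4/3)$ times the difference of two distinct cube roots of unity. Laplace's method now gives
\[
J=g(v_*(\nu))^{M-1}\Big(c(\nu)\,M^{-1/3}+O(M^{-2/3})\Big)\,,
\]
where $|c(\nu)|$ is bounded below and the error is uniform for small~$\nu$. Hence $J\neq0$ for large~$M$. \qed

\appendix
\section{The cubic oscillator}\label{A.cubic}

For $|u|,|v|<1$ and $\nu:=uv$, set $\kappa(\nu):=E_4(\nu)^{-1/4}$ for small $\nu$, where $E_4(\nu)=1+240\nu+\cdots$ is the Eisenstein series, and
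\begin{equation}\label{E.X}
X(u,v):=\kappa^2\wp-\frac1{12}\,,\qquad \wp:=\frac1{12}+\sum_{j\geq1}\frac{j\,(u^j+v^j-2\nu^j)}{1-\nu^j}\,.
\end{equation}
The series $\wp$ is the Fourier expansion of the Weierstrass function of the variable $\log u$ with periods $2\pi i$ and $\log\nu$; see~\cite[Chapters~I and~V]{Sil}. It satisfies $(u\partial_u-v\partial_v)^2\wp=6\wp^2-E_4/24$. Hence, if $u'=\kappa\omega u$ and $v'=-\kappa\omega v$ for a constant $\omega\neq0$, then
\[
X''=\omega^2(X+6X^2)\,.
\]
Since $X=u+v+O_2$ and $X'=\omega(u-v)+O_2$, the pair $(u,v)$ is a local coordinate system of the phase plane. So these are all the small solutions, and their frequency is $\kappa\omega$. The energy is a function of $\nu$ with nonzero derivative at~$0$, so $\nu$ and the action $s$ are related by a local biholomorphism. For $v=0$ we obtain the zero-energy solution $X=u/(1-u)^2$.

\end{document}
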